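# The sharp decay rate of tail entropy for real analytic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real analytic self-map of a compact manifold. We prove that its $\varepsilon$-tail entropy and its $\varepsilon$-local volume growth are at most $(\Lambda(f)\log 2+o(1))/|\log\varepsilon|$, where $\Lambda(f)$ is the growth rate of the exterior powers of $Df^n$. Both the rate and the constant are attained in every dimension at least two. The best previous general bound was $O(\log|\log\varepsilon|/|\log\varepsilon|)$. We also obtain the rate $O(1/|\log\varepsilon|)$ for the tail entropy of a large class of non-analytic maps, including all Gevrey maps.

## 1. Introduction

Let $M$ be a compact Riemannian manifold of dimension $m\ge1$ without boundary, and let $f:M\to M$ be smooth. For $n\le\infty$ put
$$B_n(x,\varepsilon)=\{y: d(f^ix,f^iy)<\varepsilon\text{ for }0\le i<n\}.$$
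Write $h(f,Y)$ for Bowen's entropy of a set $Y$, defined by separated or spanning sets. The *$\varepsilon$-tail entropy* is
$$h^*(f,\varepsilon)=\sup_x h(f,B_\infty(x,\varepsilon)).$$
For $1\le l\le m$, the *$\varepsilon$-local volume growth* is
$$v_l^*(f,\varepsilon)=\sup_\sigma\limsup_{n\to\infty}\frac1n\log^+\sup_x\int_{\sigma^{-1}B_n(x,\varepsilon)}\|\wedge^lD(f^{n-1}\circ\sigma)\|,$$
where $\sigma:[0,1]^l\to M$ ranges over $C^\infty$ maps.

### Previous results

For $C^\infty$ maps both quantities tend to zero with $\varepsilon$, by Yomdin [Y1] and Buzzi [Bu]. For analytic maps, Liao [Li] proved $h^*(f,\varepsilon)\le C(f)a(\varepsilon)$, with a non-explicit function $a(\varepsilon)\to0$ depending only on $m$.

The best general bound known to us is due to Binyamini and Novikov [BN, Theorem 5]: for analytic $f$,
$$h^*(f,\varepsilon),\ v_l^*(f,\varepsilon)\le C(f)\frac{\log|\log\varepsilon|}{|\log\varepsilon|}.\tag{1}$$
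It builds on work of Burguet, Liao and Yang [BLY] and settles a conjecture of Yomdin, who had treated surfaces [Y2]. The sharpness of (1) discussed in [BN] concerns a class larger than the analytic one.

For $C^2$ multimodal interval maps, [BLY, §2.2] gives the bound $(\log2\cdot\log^+\|f'\|_\infty+o(1))/|\log\varepsilon|$. That paper also exhibits polynomial maps with tail entropy at least $c/|\log\varepsilon|$. It asks whether the rate $1/|\log\varepsilon|$ holds for polynomial maps in higher dimensions [BLY, §2.4].

### New results

For a linear map $A$ with singular values $s_1,\dots,s_m$, write
$$\|\wedge A\|=\max_{0\le k\le m}\|\wedge^kA\|=\prod_j\max(1,s_j).$$
By submultiplicativity the limit
$$\Lambda(f)=\lim_{q\to\infty}\frac1q\log\max_x\|\wedge D_xf^q\|$$
exists. It is at most $m\log^+\|Df\|_\infty$.

**Theorem A.** *If $M$ and $f$ are real analytic, then*
$$\limsup_{\varepsilon\to0}|\log\varepsilon|\,h^*(f,\varepsilon)\le\Lambda(f)\log2 .$$
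*The same inequality holds for $v_l^*(f,\varepsilon)$, for $1\le l\le m$.*

Since $h^*(f,\varepsilon)\le h(f)<\infty$, Liao's theorem therefore holds with $a(\varepsilon)=1/|\log\varepsilon|$ for $\varepsilon\le1/2$. By [Bo, Theorem 2.4], the bound also applies to the difference between $h(f)$ and the entropy at scale $\varepsilon$.

The proof uses compactness only to obtain uniform charts along the orbit of the centre $x$. It applies unchanged to a map analytic near a compact forward invariant set, with $x$ ranging over that set. In particular, it answers the question of [BLY] affirmatively.

**Theorem B.** *For $m\ge2$, the analytic map of the flat torus $\mathbb R^m/\mathbb Z^m$ given by*
$$f(\theta,x_1,\dots,x_{m-1})=(\theta,\ \cos2\pi\theta\,\sin2\pi x_1,\ \dots,\ \cos2\pi\theta\,\sin2\pi x_{m-1})$$
*satisfies $\lim_{\varepsilon\to0}|\log\varepsilon|\,h^*(f,\varepsilon)=\Lambda(f)\log2>0$.*

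The rate, though we do not claim the constant, extends beyond analytic maps. Fix a finite smooth atlas whose charts extend past the closures of their domains. Let $\|f\|_k$ be the supremum of the partial derivatives of $f$ of order $k$ in these charts. Put
$$K_r=\max\bigl(1,\ \max_{2\le k\le r}\|f\|_k^{1/(k-1)}\bigr).$$

**Theorem C.** *For every $C^\infty$ map $f$ there is $C(f)$ such that*
$$h^*(f,e^{-3r}/K_r)\le C(f)/r\qquad\text{for all integers }r\ge2 .$$
*In particular, $h^*(f,\varepsilon)=O(1/|\log\varepsilon|)$ whenever $\log^+\|f\|_k=O(k^2)$. This includes every Gevrey map.*

The general estimates of [BLY] and [BN] give only the rate (1) for this class.

### Method

We use Yomdin's rescaling along an orbit, but no semialgebraic reparametrization. Instead, we regard a whole orbit segment as a zero of one holomorphic map in many variables. We count such zeros by a Bézout inequality with explicit dependence on the number of variables. Its proof uses interpolation determinants, in the style of Bombieri–Pila [BP] and Laurent [La]. The passage from counting to entropy is Gromov's argument with Lelong's inequality [Gr].

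## 2. A local Bézout inequality

Without a nondegeneracy condition, the number of zeros of a holomorphic map is not controlled by its size [CS]. Estimates under Jacobian lower bounds appear in [LT]; see also [BPPSS]. We need the following precise form. Let $\mathbb D$ be the open unit disc.

**Lemma 1.** *Let $F:\mathbb D^N\to\mathbb C^N$ be holomorphic with all $|F_j|\le1$, and let $t_1,\dots,t_N>0$. Let $Z$ be a set of $\nu$ zeros of $F$, with $1\le\nu<\infty$. Suppose that each $p\in Z$ satisfies*
$$|p_j|\le\tfrac12e^{-t_j}\quad(1\le j\le N),\qquad|\det DF(p)|\ge e^{-D}.$$
*Then*
$$N(\nu\,t_1\cdots t_N)^{1/N}\le D+\sum_jt_j+N\log2.\tag{2}$$

*Proof.* Choose polynomials $h_p$, for $p\in Z$, with $h_p(p)=1$ and $h_p=0$ on $Z\setminus\{p\}$. Let $H$ bound all of them on $\mathbb D^N$. Put $E=\operatorname{diag}(\frac12e^{-t_j})$.

Fix an integer $k$. There are $S=\nu\binom{k+N}{N}$ pairs $(p,\alpha)$ with $p\in Z$ and $\alpha$ a multi-index satisfying $|\alpha|\le k$. Define
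$$\varphi_{p,\alpha}=h_pF^\alpha,\qquad \ell_{p,\beta}(\varphi)=\text{the coefficient of }u^\beta\text{ in }\varphi(p+Eu).$$
We estimate the $S\times S$ determinant $\Delta=\det\bigl(\ell_{p',\beta}(\varphi_{p,\alpha})\bigr)$ in two ways.

*Lower bound.* An entry vanishes if $|\beta|<|\alpha|$. If $|\beta|=|\alpha|$, it equals $h_p(p')$ times the coefficient of $u^\beta$ in $(DF(p')Eu)^\alpha$. The matrix is therefore block triangular. Its diagonal blocks are the symmetric powers $\operatorname{Sym}^j(DF(p)E)$, for $p\in Z$ and $0\le j\le k$. We have
$$\det\operatorname{Sym}^jA=(\det A)^{\binom{j+N-1}{N}},\qquad\sum_{j=0}^k\binom{j+N-1}{N}=\frac{k}{N+1}\binom{k+N}{N}.$$
Hence
$$\log|\Delta|\ge-\frac{kS}{N+1}\Bigl(D+\sum_jt_j+N\log2\Bigr).\tag{3}$$

*Upper bound.* By Cauchy's inequalities, the Taylor coefficients of $\varphi_{p,\alpha}$ at $0$ are bounded by $H$. Applied on $\{|u_j|\le1\}$, they also give $|\ell_{p,\beta}(z^\gamma)|\le e^{-t\cdot\gamma}$.

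Expand every $\varphi_{p,\alpha}$ in monomials and use multilinearity of the determinant. The resulting series converges absolutely, and only tuples of distinct monomials contribute.

Let $W$ be the least value of $\sum_{i=1}^St\cdot\gamma_i$ over distinct multi-indices $\gamma_1,\dots,\gamma_S$. For $0<\theta<1$,
$$|\Delta|\le S!\,H^S\sum_{\gamma_1,\dots,\gamma_S\text{ distinct}}e^{-\sum_it\cdot\gamma_i}\le S!\,H^Se^{-(1-\theta)W}\prod_j(1-e^{-\theta t_j})^{-S}.$$
Thus $\log|\Delta|\le-(1-\theta)W+o(kS)$ as $k\to\infty$ with all other data fixed.

The number of $\gamma$ with $t\cdot\gamma\le x$ is asymptotic to $x^N/(N!\prod t_j)$. So the $i$-th smallest value of $t\cdot\gamma$, counted with multiplicity, is asymptotic to $(i\,N!\prod t_j)^{1/N}$. Summing, and using $S\cdot N!\sim\nu k^N$, gives
$$W\sim\frac{N}{N+1}\,kS\,(\nu\,t_1\cdots t_N)^{1/N}.$$
Compare with (3), let $k\to\infty$, and then let $\theta\to0$. ∎

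**Corollary 2.** *In Lemma 1, suppose that $t_j=(2-b_j)T$, where $T>0$ and $0\le b_j\le1$. Then*
$$\log\nu\le\frac{D+N\log2}{2T}+\Bigl(\log2-\frac12\Bigr)\sum_jb_j.$$

*Proof.* Divide (2) by $2NT$, take logarithms, and apply $\log x\le x-1$ on the right. This gives
$$\log\nu+\sum_j\log(1-b_j/2)\le\frac{D+N\log2}{2T}-\frac12\sum_jb_j .$$
By convexity, $-\log(1-b/2)\le b\log2$ for $0\le b\le1$. ∎

## 3. Counting orbits

Let $\mathbb B$ be the open Euclidean unit ball of $\mathbb C^m$. Fix $\lambda\ge0$ and an integer $T\ge1$. Put
$$\delta=\frac{e^{-T}}{2\sqrt m\,T},\qquad\omega=\frac{\lambda\log2+2m+\frac m4\log(mT)}{T}.\tag{4}$$

A *chain* is a sequence of holomorphic maps $g_i:\mathbb B\to\mathbb C^m$, $1\le i\le n$, of the form $g_i(z)=A_iz+Q_i(z)$, where $A_i$ is linear and
$$\|\wedge A_i\|\le e^\lambda,\qquad\|Q_1(z)\|\le1,\qquad\|Q_i(z)\|\le\|z\|^2\quad(i\ge2).$$
The weaker condition on $Q_1$ is needed only for volume growth.

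Let $N=m(n+1)$. Define the orbit map
$$\Phi(w)=(z_0,\dots,z_n)\in\mathbb C^N,\qquad z_0=w,\quad z_i=g_i(z_{i-1}),$$
on the open set $U$ where all $\|z_i\|<\delta$. For a set $I$ of $m$ of the $N$ scalar coordinates, let $\Phi_I:U\to\mathbb C^m$ consist of those components of $\Phi$. Put $J_I=\det D\Phi_I$.

**Proposition 3.** *For every $I$ and every $y\in\mathbb C^m$,*
$$\#\{w\in U:\Phi_I(w)=y,\ |J_I(w)|\ge1\}\le\mathcal N_n:=e^{m+(n+1)\omega}.$$

*Proof.* Take any $\nu\ge1$ of these points, with $\nu$ finite, and let $Z$ be the set of their images under $\Phi$. Necessarily $y\in\mathbb D^m$.

*The equations.* Put $P_i=\frac13(\mathrm{Id}+A_iA_i^*)^{-1/2}$ and $\lambda'=\lambda+2m$. Then
$$\|P_i\|\le\tfrac13,\qquad\|P_iA_i\|\le\tfrac13,\qquad\det P_i\ge(3\sqrt2)^{-m}e^{-\lambda}\ge e^{-\lambda'}.$$
On $\mathbb B^{n+1}$ define
$$F(z)=\Bigl(\tfrac12(z_I-y),\ P_1(z_1-g_1(z_0)),\ \dots,\ P_n(z_n-g_n(z_{n-1}))\Bigr).$$
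Its components are bounded by $1$, and it vanishes on $Z$.

The change of variables $z\mapsto(z_0,(z_i-g_i(z_{i-1}))_{i\ge1})$ has Jacobian $1$ and makes $DF$ block triangular. Therefore, on $Z$,
$$|\det DF|=2^{-m}|J_I|\prod_i\det P_i\ge e^{-(n+1)\lambda'}.\tag{5}$$

*Adapted coordinates.* Divide the times $0,\dots,n$ into the block $\{0\}$ followed by consecutive blocks of length $T$, the last possibly shorter. There are at most $n/T+2$ blocks.

For a block $\{a,\dots,a+\ell-1\}$, write $z'=(z_a,\dots,z_{a+\ell-1})$. Consider the linear map
$$\mathcal Lz'=\bigl(P_i(z_i-A_iz_{i-1})\bigr)_{a<i<a+\ell}$$
from $\mathbb C^{m\ell}$ to $\mathbb C^{m(\ell-1)}$. Its norm is at most $1$. Choose unitary coordinates $\xi_j$ on $\mathbb C^{m\ell}$ such that
$$\|\mathcal Lz'\|^2=\sum_j\mu_j^2|\xi_j|^2,\qquad0\le\mu_j\le1.$$

In the original coordinates, deleting the first $m$ columns of $\mathcal L$ leaves a block triangular matrix with determinant at least $e^{-\ell\lambda'}$. So exactly $m$ of the $\mu_j$ vanish. By the Cauchy–Binet formula, the product of the others is at least $e^{-\ell\lambda'}$.

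Set $b_j=\min(1,T^{-1}\log(1/\mu_j))$, with $b_j=1$ if $\mu_j=0$. The sum of the $b_j$ over this block is at most $m+\ell\lambda'/T$. Summing over all blocks,
$$\sum_{j=1}^Nb_j\le2m+\frac{(n+1)(m+\lambda')}{T}.\tag{6}$$

Use $\zeta_j=\sqrt{mT}\,\xi_j$, for all blocks together, as coordinates on $\mathbb C^N$. The polydisc $\{|\zeta_j|<1\}$ is contained in $\mathbb B^{n+1}$.

At a point of $Z$ we have $z_i-A_iz_{i-1}=Q_i(z_{i-1})$, and only indices $i\ge2$ occur in the maps $\mathcal L$. Hence, in each block, $\|z'\|\le\sqrt T\delta$ and $\|\mathcal Lz'\|\le\sqrt T\delta^2$. It follows that
$$|\zeta_j|\le\sqrt m\,T\min(\delta,\delta^2/\mu_j)\le\tfrac12\min(e^{-T},e^{-2T}/\mu_j)=\tfrac12e^{-(2-b_j)T}.$$

*The count.* By (5), Corollary 2 applies in the coordinates $\zeta$ with
$$D=(n+1)\bigl(\lambda'+\tfrac m2\log(mT)\bigr).$$
Together with (6), it gives
$$\log\nu\le m+\frac{n+1}{T}\Bigl(\lambda\log2+\frac m4\log(mT)+m\bigl(\tfrac72\log2-\tfrac12\bigr)\Bigr).$$
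Since $\frac72\log2-\frac12<2$, the proposition follows. ∎

## 4. Proof of Theorem A

### Rescaling

By translating finitely many analytic charts, choose for each $x\in M$ a chart $\chi_x$ with $\chi_x(x)=0$. We take these charts to be defined on balls of a uniform radius and to be $K$-bi-Lipschitz, with $K$ independent of $x$.

By compactness there are $\rho>0$ and $L\ge2$ such that every $f_x=\chi_{fx}\circ f\circ\chi_x^{-1}$ extends holomorphically to $\rho\mathbb B$, with $\|f_x(z)\|\le L\|z\|$.

The composition $f_x^q=f_{f^{q-1}x}\circ\dots\circ f_x$ is holomorphic on $\rho L^{-q}\mathbb B$. On this ball, both it and its linear part are bounded by $\rho$. By the Schwarz lemma, their difference is at most $2\rho^{-1}L^{2q}\|z\|^2$. Put
$$s=\tfrac12\rho L^{-2q},\qquad G_x(z)=s^{-1}f_x^q(sz).$$
Then $G_x(z)=Az+Q(z)$ on $\mathbb B$, with $\|Q(z)\|\le\|z\|^2$ and $\|\wedge A\|\le e^\lambda$, where
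$$\lambda=\log\max_x\|\wedge D_xf^q\|+2m\log K=q\Lambda(f)+o(q).$$

For small $\varepsilon$, take $q=\lceil|\log\varepsilon|^{1/2}\rceil$. Let $T$ be the largest integer for which the number $\delta$ in (4) satisfies $K\varepsilon/s\le\delta/2$. Then $T=|\log\varepsilon|-O(q)$ and $\log T=o(q)$. Therefore
$$\frac\omega q=\frac{\Lambda(f)\log2+o(1)}{|\log\varepsilon|}.$$
We now fix $\varepsilon$ and show that $h^*(f,\varepsilon)$ and $v_l^*(f,\varepsilon)$ are at most $\omega/q$.

### Tail entropy

Fix $x$ and take the chain $g_i=G_{f^{q(i-1)}x}$. The set $\Gamma=\Phi(U)$ is a closed complex submanifold of $(\delta\mathbb B)^{n+1}$ of dimension $m$. By the Cauchy–Binet formula,
$$\operatorname{vol}_{2m}\Gamma=\sum_I\int_U|J_I|^2.$$
The region $\{|J_I|<1\}$ contributes at most $\pi^m$ to each integral. The real Jacobian of $\Phi_I$ is $|J_I|^2$, and $\Phi_I(U)\subset\mathbb D^m$. By the area formula and Proposition 3, the remaining region contributes at most $\pi^m\mathcal N_n$. Thus
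$$\operatorname{vol}_{2m}\Gamma\le2\pi^mN^m\mathcal N_n.\tag{7}$$

We use Lelong's inequality [Ch, §15]. A closed analytic subset of pure dimension $m$ in a Euclidean ball of radius $\eta$, passing through the centre, has volume at least $\pi^m\eta^{2m}/m!$. This holds in any ambient dimension.

Each $y\in B_\infty(x,\varepsilon)$ gives a point of $\Gamma$ with components
$$z_i=s^{-1}\chi_{f^{qi}x}(f^{qi}y),\qquad\|z_i\|\le\delta/2.$$
Consider an $(n+1,\eta')$-separated subset of $B_\infty(x,\varepsilon)$ for $f^q$. The open balls of radius $\eta=\min(\delta/4,\eta'/(2Ks))$ about the corresponding points of $\Gamma$ are disjoint and lie in $(\delta\mathbb B)^{n+1}$. By (7) and Lelong's inequality, the subset has at most
$$2\,m!\,\eta^{-2m}N^m\mathcal N_n$$
elements. Letting $n\to\infty$ and then $\eta'\to0$ gives $h(f^q,B_\infty(x,\varepsilon))\le\omega$.

By uniform continuity, $h(f^q,Y)=q\,h(f,Y)$ for every set $Y$. Hence $h^*(f,\varepsilon)\le\omega/q$.

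### Volume growth

Fix $\sigma$ and $\gamma>0$. The constants in this subsection are independent of $n$ and $x$. Since $Df$ is bounded, it suffices to estimate the volume of $f^{q(n-1)}\circ\sigma$ on
$$V=\{u:d(f^{qi}\sigma(u),f^{qi}x)<\varepsilon\text{ for }0\le i<n\}.$$

Divide $[0,1]^l$ into $\lceil e^{\gamma n}\rceil^l$ equal cubes. In a cube meeting $V$, choose $u_0\in V$ and put
$$\tilde\sigma(w)=s^{-1}\chi_x\circ\sigma\bigl(u_0+2\sqrt l\,\delta^{-1}e^{-\gamma n}w\bigr).$$
The cube corresponds to a subset of $\{\|w\|\le\delta/2\}$.

Let $P$ be the Taylor polynomial of $\tilde\sigma$ at $0$ of a fixed degree $k$. On the cube, $\|P-\tilde\sigma\|_{C^1}=O(e^{-k\gamma n})$. Also $\|P(0)\|\le\delta/2$, and the other coefficients of $P$ are $O(e^{-\gamma n})$. So, for large $n$, we obtain a chain with $A_1=0$ by setting
$$g_1(w,w')=P(w)\quad\text{for }(w,w')\in\mathbb C^l\times\mathbb C^{m-l},\qquad g_i=G_{f^{q(i-2)}x}\quad(2\le i\le n).$$

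The maps $G_y$ have uniformly bounded first and second derivatives on $\frac12\mathbb B$. At points of $V$, replacing $\tilde\sigma$ by $P$ therefore changes the iterates and their first derivatives by $O(C_1^ne^{-k\gamma n})$, where $C_1$ is independent of $k$. Fix $k$ so large that this error tends to zero.

For large $n$, the contribution of the cube to the volume is then at most a constant times
$$1+\sum_{I'}\int_{\{w\in\mathbb R^l:\,(w,0)\in U\}}\Bigl|\det\frac{\partial(z_n)_{I'}}{\partial w}\Bigr|\,dw,$$
where $I'$ ranges over the sets of $l$ coordinates of $z_n$.

The determinant equals $\pm J_I$, where $I$ consists of $I'$ and the coordinates $w'$ of $z_0$. Split the integral according to whether $|J_I|<1$. The real area formula and Proposition 3 bound it by $2^l(1+\mathcal N_n)$.

The total volume is thus $O(e^{(l\gamma+\omega)n})$. Letting $\gamma\to0$ gives $v_l^*(f,\varepsilon)\le\omega/q$. This proves Theorem A. ∎

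*Remark.* One may also take $\lambda=mq\log L$. So the bound $O(1/|\log\varepsilon|)$ is uniform over all maps sharing the constants $\rho$ and $L$. In particular, it is locally uniform in the complexification topology of [Li].

## 5. Proof of Theorem B

The first row of $Df^q$ is $(1,0,\dots,0)$, and each other row has norm at most $(q+1)(2\pi)^q$. Hadamard's inequality for minors gives $\Lambda(f)\le(m-1)\log2\pi$. The fixed point $0$ shows that equality holds. By Theorem A, it remains to prove the lower bound for $h^*$.

For $a\in[0.9,1]$ put
$$\phi_a(x)=a\sin2\pi x,\qquad\beta_a(y)=\frac1{2\pi}\arcsin(y/a).$$
The inverse branch $\beta_a$ maps $[-0.8,0]$ into itself and fixes $0$. On that interval,
$$0<\beta_a'<\tfrac12,\qquad\beta_a'(y)\le(2\pi a)^{-1}(1+C|y|).$$
Hence $(\beta_a^k)'\le C'(2\pi a)^{-k}$. All constants here are absolute.

For small $\varepsilon$ put
$$\eta=\frac{\varepsilon}{3\sqrt m},\qquad J=[-\tfrac34-\eta,-\tfrac34+\eta],\qquad y_0=-\tfrac34+2\eta.$$
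For each $k\ge4$, the intermediate value theorem gives $a\in(0.9,1)$ with $a-1=\beta_a^k(y_0)$. Then $1-a\le2^{-k}$, so $(\beta_a^k)'\le C''(2\pi)^{-k}$.

Choose the least $k\ge4$ with $3C''(2\pi)^{-k}\le\eta$, and a corresponding $a$. Then
$$k=\frac{|\log\varepsilon|}{\log2\pi}+O(1),\qquad\beta_a^k(J)\subset[a-1-\eta^2,\ a-1).$$

The function $\phi_a-1$ maps each half of $J$ homeomorphically onto $[a\cos2\pi\eta-1,\ a-1]$, which contains $[a-1-\eta^2,\ a-1]$. So there are disjoint closed intervals $J_-,J_+\subset J$ that it maps onto $\beta_a^k(J)$.

Modulo $1$, the map $\phi_a^{k+1}$ sends each of $J_\pm$ homeomorphically onto $J$. The intermediate images are the intervals $\beta_a^j(J)$, each of length at most $2\eta$.

Let $Y$ be the set of points whose $\phi_a^{k+1}$-orbit stays in $J_-\cup J_+$. Every itinerary in $\{-,+\}^{\mathbb N}$ occurs in $Y$, and the $\phi_a$-orbits of any two points of $Y$ stay within $2\eta$ of each other.

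Choose $\theta$ with $\cos2\pi\theta=a$. Then $\{\theta\}\times Y^{m-1}$ lies in a single ball $B_\infty(x,\varepsilon)$. Counting itineraries gives
$$h^*(f,\varepsilon)\ge\frac{(m-1)\log2}{k+1}=\frac{\Lambda(f)\log2+o(1)}{|\log\varepsilon|}.\qquad∎$$

## 6. Proof of Theorem C

Lemma 1 is not available for smooth maps. We replace it by a rank estimate for the classical Bézoutian determinant.

In this section $|\cdot|$ is the maximum norm, and $C$ denotes constants depending only on $m$. The integer $r$ is large in terms of $m$. Put $R=e^r$, $X=[-1,1]^m$ and $N=m(n+1)$, with $n\ge1$.

For a smooth function $a(z_0,\dots,z_n)$ on $X^{n+1}$ and $k\le r$, define
$$[a]_k=\sup_z\sum_\alpha R^{|\alpha|}\frac{|\partial^\alpha a(z)|}{\alpha!}.$$
The sum is over multi-indices $\alpha=(\alpha_0,\dots,\alpha_n)$ of order at most $k$ *in each variable $z_i$ separately*. For multi-indices, $|\alpha|$ still denotes the total order. For vectors and matrices we take the maximum over entries.

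Leibniz's rule gives $[ab]_k\le[a]_k[b]_k$. Since $k\le R$, we also have $[Da]_{k-1}\le[a]_k$. For $p\in X^{n+1}$ put $a^p(z)=\int_0^1Da(p+t(z-p))\,dt$. Then
$$a(z)-a(p)=a^p(z)(z-p),\qquad a^p(p)=Da(p),\qquad[a^p]_{k-1}\le[a]_k.\tag{8}$$

**Lemma 4.** *Let $Z\subset X^{n+1}$ be finite and $0<\kappa\le1$. Suppose that for each $p\in Z$ there is a function $a_p$ vanishing on $Z\setminus\{p\}$, with $[a_p]_{r-2}\le1$ and $|a_p(p)|\ge\kappa$. Then $\#Z\le C^n\kappa^{-C/r}$.*

*Proof.* Put $d=r-2$ and $\tau=(m+1)/d\le\frac12$.

First let $a$ be a function on $X$ with $|\partial^\alpha a|\le\alpha!R^{-|\alpha|}$ for $|\alpha|\le d$. For each $j\ge0$, partition $X$ into $2^{jm}$ dyadic cubes $I$, with centres $c_I$. Let $T_Ia$ be the Taylor polynomial of degree $d-1$ at $c_I$, and let $I'$ be the parent of $I$. Telescoping gives, pointwise,
$$a=T_Xa+\sum_{j\ge1}\sum_I\mathbf 1_I\,(T_Ia-T_{I'}a).$$

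Expand each term in the functions $\mathbf 1_I(z)(2^j(z-c_I))^\beta$ with $|\beta|<d$. These functions are bounded by $1$. For $j=0$ the coefficients are at most $R^{-|\beta|}$. For $j\ge1$ they equal
$$2^{-j|\beta|}\,\partial^\beta(a-T_{I'}a)(c_I)/\beta!,$$
and Taylor's formula bounds them by $(2m/R)^d2^{-jd}$.

We have obtained an expansion $a=\sum_\mu\ell_\mu(a)e_\mu$ with $|e_\mu|\le1$ and $|\ell_\mu(a)|\le w_\mu$, where
$$\sum_\mu w_\mu^\tau\le(1-R^{-\tau})^{-m}+d^m(2m/R)^{m+1}\sum_{j\ge1}2^{-j}\le C.$$

Each $\ell_\mu$ is a finite linear combination of derivatives evaluated at points. It therefore commutes with differentiation in other variables, and we may expand $a_p$ successively in $z_0,\dots,z_n$. The coefficient of $\prod_ie_{\mu_i}(z_i)$ is at most $\prod_iw_{\mu_i}$ in absolute value.

The diagonal matrix $(a_p(p'))_{p,p'\in Z}$ is thus an absolutely convergent sum of matrices of rank at most one, with operator norms at most $\#Z\prod_iw_{\mu_i}$. For $0<\tau\le1$, the sum of the $\tau$-th powers of the singular values is a subadditive function of the matrix [Mc]. Hence
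$$\#Z\,\kappa^\tau\le(\#Z)^\tau C^{n+1}.$$
Since $\tau\le\frac12$, this gives $\#Z\le C^{2n+2}\kappa^{-2\tau}$. ∎

Now let $g_1,\dots,g_n:X\to\mathbb R^m$ be smooth maps with $[g_i]_r\le R^3$. Define the orbit map $\Phi$ as in Section 3, on the open set
$$U=\{w:\Phi(w)\in(-1,1)^N\}.$$

**Lemma 5.** *Let $c$ be a constant depending only on $m$. Let $G:X^{n+1}\to\mathbb R^m$ satisfy $[G]_{r-1}\le R^{cn}$. For each $y$, the equation $G\circ\Phi=y$ has at most $C^n$ solutions in $U$ at which $|\det D(G\circ\Phi)|\ge R^{-cn}$.*

*Proof.* Let $p=\Phi(w)$ and $z=\Phi(w')$. Applying (8) to each $g_i$ gives
$$z_i-p_i=g_i^{p_{i-1}}(z_{i-1})\cdots g_1^{p_0}(z_0)\,(w'-w).\tag{9}$$
Substituting this in (8) for $G$ gives
$$G(z)-G(p)=B_p(z)(w'-w).$$
Here $B_p$ is an $m\times m$ matrix function defined on all of $X^{n+1}$. It satisfies $[B_p]_{r-2}\le R^{Cn}$ and $B_p(p)=D(G\circ\Phi)(w)$.

If $w\ne w'$ are both solutions, then $\det B_p(z)=0$. Apply Lemma 4 to any finite set of the solutions in question, taking $a_p$ to be $\det B_p$ divided by its norm. We may take $\kappa=R^{-Cn}$, and then $\kappa^{-C/r}\le C^n$. ∎

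The next proof adapts two classical ideas: the Vitushkin–Ivanov slicing argument for metric entropy (see [YC]), and Alexandrov's gradient image argument.

**Lemma 6.** *Fix $0<\eta\le\frac12$, and let $n$ be large in terms of $m,r,\eta$. Suppose $E\subset U$ and the points $\Phi(w)$, $w\in E$, are $\eta$-separated and lie in $[-\frac12,\frac12]^N$. Then $\#E\le C^n$.*

*Proof.* By (9), $\Phi$ is $H$-Lipschitz on $U$ with $H=R^{Cn}$. Put
$$\eta_1=\frac{\eta}{2m+4},\qquad\theta=R^{-n}H^{-m},\qquad\gamma=\frac{\theta^2}{m+2}.$$
We take $n$ large enough that $2\theta<\eta_1$.

*Choice of grids.* For each of the $N$ scalar coordinates, choose independently a uniformly random translate of $\eta_1\mathbb Z$. The set $\Phi(U)$ is covered by at most $(3H/\theta)^m$ sets of diameter at most $\theta$. So the probability that some point of $\Phi(U)$ has $m+1$ coordinates within $\theta$ of their grids is at most
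$$(3H/\theta)^mN^{m+1}(4\theta/\eta_1)^{m+1}.$$
This is less than $1$ for large $n$. Fix grids for which there is no such point.

*Trapping regions.* Given $w\in E$, start with $w_0=w$ and $\psi_0=0$. Suppose we have $w_k\in U$ and
$$\psi_k=\sum_{i=1}^k(\Phi_{j_i}-c_i)^2,\qquad\psi_k(w_k)\le k\gamma,$$
where $k\le m$, the $\Phi_{j_i}$ are distinct scalar coordinates, and $c_i$ is a grid value for $\Phi_{j_i}$. Let $W$ be the component of the open set $\{\psi_k<(k+1)\gamma\}\subset U$ that contains $w_k$.

If $|\Phi-\Phi(w_k)|<\eta_1$ on $W$, stop. Otherwise, follow a path in $W$ from $w_k$ until some coordinate first changes by $\eta_1$. This coordinate is new, because the old ones vary by less than $2\theta$ on $W$. It takes a grid value at some point $w_{k+1}$ on this part of the path. Add the corresponding square to obtain $\psi_{k+1}$. Then
$$\psi_{k+1}(w_{k+1})\le(k+1)\gamma,\qquad|\Phi(w_{k+1})-\Phi(w_k)|\le\eta_1.$$

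The process stops with $k\le m$. Otherwise $\Phi(w_{m+1})$ would have $m+1$ coordinates within $\theta$ of their grids.

On the final region $W$ we have $|\Phi-\Phi(w)|<\eta/2$. So the regions belonging to different points of $E$ are disjoint, and each has compact closure in $U$. Consequently $\psi_k=(k+1)\gamma$ on $\partial W$, whereas $\psi_k(w_k)\le k\gamma$.

For every $|y|<\gamma/(2m)$, the function $\psi_k-\langle y,\cdot\rangle$ therefore attains its minimum over $\overline W$ inside $W$. Thus $\nabla\psi_k=y$ has a solution in $W$.

*Counting.* At most $(m+1)(3N/\eta_1)^m$ different functions $\psi$ can occur. Fix one of them.

By the area formula, the image under $\nabla\psi$ of $\{|\det D^2\psi|<(\gamma/(4m))^m\}$ has measure at most $(\gamma/(2m))^m$. This is less than the measure of the cube $\{|y|<\gamma/(2m)\}$. Choose $y$ in that cube and outside this image.

The chain rule writes $\nabla\psi$ as $G\circ\Phi$ with $[G]_{r-1}\le R^{Cn}$. Also $(\gamma/(4m))^m\ge R^{-Cn}$. By Lemma 5, at most $C^n$ of the regions belong to $\psi$. The number of functions $\psi$ is polynomial in $n$, so the lemma follows. ∎

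*Proof of Theorem C.* Take translated $K$-bi-Lipschitz charts $\chi_x$ from the fixed atlas, and define $f_x$ and $f_x^q$ as in Section 4. Put
$$L=2+m+m\|f\|_1,\qquad q=\lfloor r/\log L\rfloor,\qquad s=\frac1{4mK_rR^2}.$$
Then $L^q\le R$. For $r$ large in terms of $f$, the map $G_x(z)=s^{-1}f_x^q(sz)$ is defined on $X$ and bounded there by $R$.

Let $P$ be the Taylor polynomial of degree $r$ of some $f_x$ at any point, with its constant term removed. For complex $z$ with $|z|\le1/(2mK_r)$,
$$|P(z)|\le m\|f\|_1|z|+\sum_{k\ge2}m^kK_r^{k-1}|z|^k\le L|z|.$$
At each point of $X$, the derivatives of $G_x$ of orders $1,\dots,r$ agree with those at $0$ of a composition $s^{-1}P_q\circ\dots\circ P_1(sz)$ of such polynomials. This composition is bounded by $2R^2$ on the complex polydisc $|z|\le2R$. Cauchy's inequalities give
$$[G_x]_r\le2^{m+1}R^2\le R^3.$$

Let $\varepsilon=R^{-3}/K_r$. In the rescaled charts, the $f^q$-orbits of points of $B_\infty(x,\varepsilon)$ have norm at most $K\varepsilon/s=4mK/R$. This is at most $\frac12$ for large $r$. Lemma 6, applied to $g_i=G_{f^{q(i-1)}x}$, gives
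$$h^*(f,\varepsilon)\le\frac{\log C}{q}\le\frac{C(f)}r.$$
The finitely many remaining values of $r$ are covered by $h^*(f,\varepsilon)\le h(f)<\infty$.

Finally, suppose $\|f\|_k\le e^{Ak^2}$ for all $k\ge 1$, with $A>0$. Then $K_r\le e^{2Ar}$. Taking $r=\lfloor|\log\varepsilon|/(3+2A)\rfloor$ and using the monotonicity of $h^*(f,\cdot)$ gives $h^*(f,\varepsilon)=O(1/|\log\varepsilon|)$. ∎
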